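\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{mathtools,amssymb}
\usepackage[margin=1.12in]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\sph}{\mathbb S^2}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\bz}{{\bar\zeta}}
\newcommand{\sing}{\operatorname{sing}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Jac}{\operatorname{Jac}}
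\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cC}{\mathcal C}
\newcommand{\ba}{\mathbf a}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=2em}
\allowdisplaybreaks[1]
\title[Prescribed singular sets for maps into the round sphere]{Stable stationary harmonic maps into the round sphere with prescribed singular sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Jiang, Li and Yu disproved the codimension-three conjecture for stationary harmonic maps, using a smooth target metric built for the purpose. We show that the conjecture fails for the round two-sphere, and that it fails for stable maps. For $n\ge3$, every closed $\cH^{n-2}$-null subset of an $(n-2)$-plane is the singular set of a stationary harmonic map from $(\R^n,g)$ into the round $\sph$, where $g$ is smooth and arbitrarily close to the Euclidean metric. Under a Hardy inequality, which is automatic for $n=3$, the map is stable on a prescribed ball. We also obtain stable counterexamples on Euclidean balls with smooth targets. The case in which both metrics are real analytic remains open.
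\end{abstract}
\maketitle

\section{Introduction}

Let $u$ be a $W^{1,2}$ map from a smooth Riemannian $n$-manifold into a compact Riemannian manifold $N$. It is \emph{weakly harmonic} if the energy
\[
E(u)=\frac12\int|\mathrm du|^2\dd\mathrm{vol}
\]
is critical at $u$ under variations of the values. It is \emph{stationary} if the energy is also critical under reparametrizations of the domain, and \emph{stable} if the second variation under variations of the values is nonnegative. Weakly harmonic maps are smooth when $n=2$ \cite{Helein}, and may be nowhere continuous when $n\ge3$ \cite{Riviere}.

For energy minimizers, Schoen and Uhlenbeck \cite{SU} proved that
\begin{equation}\label{eq:three}
\dim_{\cH}\sing u\le n-3.
\end{equation}
The singular set is then rectifiable, by work of Simon \cite{Simon95} for analytic targets and of Naber and Valtorta \cite{NV17} in general. For stationary maps, the theorems of Evans \cite{Evans} and Bethuel \cite{Bethuel} give only
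\begin{equation}\label{eq:two}
\cH^{n-2}(\sing u)=0.
\end{equation}
Lin \cite{Lin} traced the gap to harmonic two-spheres, which can concentrate along sets of codimension two. Such concentration is visible at the isolated singularities of Hardt, Lin and Poon \cite{HLP}. The energy identity of Naber and Valtorta \cite{NV24} describes it quantitatively; see \cite{DWW,LiWang} for recent related work.

Stability closes the gap for many targets. The bound \eqref{eq:three} holds for stable stationary maps when $N$ carries no stable harmonic two-sphere \cite{Hsu}. For the round spheres $\mathbb S^m$ with $m\ge3$, following \cite{HongWang,LinWang}, X.~Li \cite{XLi} proved the sharp bound
\begin{equation}\label{eq:stable-spheres}
\dim_{\cH}\sing u\le n-\min\{m+1,7\}.
\end{equation}
These results do not apply to $\sph$.

The \emph{codimension-three conjecture} asserted \eqref{eq:three} for all stationary maps. Jiang, Li and Yu \cite{JLY} recently disproved it. They realized each compact null subset of an axis in the flat torus $\T^3$ as the singular set of a stationary map into $\sph\times\T^3$, with a smooth metric depending on the set. As they point out, their theorem says nothing about a fixed round target, about analytic targets, or about stable maps. We show that none of these three restrictions restores \eqref{eq:three} on smooth Riemannian domains, even when all are imposed together.

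\subsection{Main results}
Put $k=n-2$ and write points of $\R^n$ as $(\zeta,y)\in\C\times\R^k$. Identify the unit round sphere $\sph$ with $\C\cup\{\infty\}$ by stereographic projection, and let $U_0(\zeta,y)=\zeta$. For a closed set $K\subset\R^k$ put $S_K=\{0\}\times K$. We say that $K$ satisfies \emph{Hardy's inequality} if
\begin{equation}\label{eq:hardy}
\int\frac{|\phi|^2}{\dist(y,K)^2}\dd y\le C_K\int|\nabla\phi|^2\dd y
\qquad\text{for all }\phi\in C_c^\infty(\R^k\setminus K).
\end{equation}
This holds with $C_K=4$ for every nonempty closed $K\subset\R$, and hence for its product with $\R^{k-1}$.

\begin{theorem}\label{thm:main}
Let $n\ge3$, let $K\subset\R^{n-2}$ be a nonempty closed set of Lebesgue measure zero, and let $R_0>0$. For all large $M$ there are a smooth metric $g_M$ on $\R^n$ and a map $v_M\in W^{1,2}_{\mathrm{loc}}(\R^n,\sph)$ such that:
\begin{enumerate}
\item $v_M$ is a stationary weakly harmonic map from $(\R^n,g_M)$ into the round sphere;
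\item $v_M$ is smooth off $S_K$ and essentially discontinuous at each point of $S_K$;
\item as $M\to\infty$, $g_M$ converges to the Euclidean metric uniformly with all derivatives, and the energy of $v_M$ stays locally bounded; for $|\zeta|\ge e^{-M}$, $g_M$ is Euclidean and $v_M=U_0$;
\item if $K$ satisfies \eqref{eq:hardy}, in particular if $n=3$, then $v_M$ is stable on $\C\times B^k_{R_0}$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:sharp}
Let $n\ge3$, and let $\Psi$ be a Hausdorff gauge with $\Psi(s)/s^{n-2}\to\infty$ as $s\to0$. There are smooth metrics on $B_1^n$, arbitrarily $C^\infty$-close to the Euclidean one, that admit a stable stationary harmonic map $u$ into the round $\sph$ with
\[
\dim_{\cH}\sing u=n-2,\qquad \cH^\Psi(\sing u)>0.
\]
Apart from stability, the same holds for every non-flat compact symmetric space as target.
\end{corollary}

So \eqref{eq:two} cannot be improved by any gauge, and \eqref{eq:stable-spheres} does not extend to $m=2$. The same maps give stable examples on flat domains, if the target metric is adjusted as in \cite{JLY}.

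\begin{theorem}\label{thm:flat}
Let $n,K,R_0$ be as in Theorem~\ref{thm:main}. There are smooth metrics on $\sph\times\T^n$, arbitrarily $C^\infty$-close to a round--flat product, that admit a stationary harmonic map from the Euclidean ball $B^n_{R_0}$ with singular set $S_K\cap B^n_{R_0}$. If $K$ satisfies \eqref{eq:hardy}, the map is stable.
\end{theorem}

In each theorem one of the two metrics is standard and the other is only smooth. We do not decide whether \eqref{eq:three} holds when both are real analytic, for instance for maps from a Euclidean ball into the round sphere.

\subsection{Outline of the construction}
We keep the scheme of \cite{JLY}. A bubble is placed on each slice $\C\times\{y\}$, with a scale $\la(y)$ that vanishes to infinite order on $K$. The equation is solved exactly in a tube of radius $\rho\gg\la$, and the solution is cut off. A flux computation then shows that stationarity follows from the nullity of $K$. Prescribing singular sets by adjusting a smooth metric goes back to Simon's work on stable minimal hypersurfaces \cite{Simon23}; see also \cite{DHLS}. Three steps require new arguments.

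\smallskip
\noindent\emph{The metric correction.}
A small change of the domain metric changes the tension only by a small multiple of the derivatives of the map. It cannot absorb the error made by cutting a bubble off to a constant. We therefore attach the bubble to the submersion $U_0$, starting from the holomorphic maps
\[
U_\ell(\zeta)=\zeta+\ell/\zeta.
\]
Where the map is a submersion, the correction reduces to a linear divergence equation for a symmetric tensor on $\sph$.

\smallskip
\noindent\emph{The harmonic core.}
The maps $U_\ell$ are not rotationally equivariant, so the radial power series of \cite{JLY} is not available. We solve an elliptic problem in which the scale $\ell(y)$ is one of the unknowns. Two discrete symmetries remove the translation modes. The linear estimates lose only powers of $\log(1/\la)$, and the thinness of the tube compensates for this. They rest on the classical factorization of the Jacobi operator through $\bar\partial$. Coercivity with logarithmic losses and modulation of the scale are familiar from the blow-up analysis in \cite{RR,MRR}.

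\smallskip
\noindent\emph{Stability.}
Variations of the scale have kinetic energy with weight $\log(1/\la)$, and they feel a potential of size $|\nabla\log\la|^2$. We take
\[
\la\approx\exp\bigl(-|\log\dist(y,K)|^{3/2}\bigr).
\]
This vanishes to infinite order, but slowly enough for Hardy's inequality to control the potential. Translations of the bubble are handled by an exact Jacobi field.

\smallskip
Section~\ref{sec:repair} contains the metric correction, and Section~\ref{sec:construction} constructs the map. Section~\ref{sec:verification} treats its first and second variations. The main results are proved in Section~\ref{sec:main-proof}.

\section{Reduction to an almost harmonic map}\label{sec:repair}
We show that a map which is harmonic in a thin tube, and very close to $U_0$ elsewhere, is harmonic for a nearby domain metric. We first fix the scales.

Put $r=|\zeta|$, $\Omega=\R^k\setminus K$ and $\delta=\min\{1,\dist(\cdot,K)\}$. The regularized distance \cite[Chapter~VI]{Stein} gives $\tilde\delta\in C^\infty(\Omega)$ with $c\delta\le\tilde\delta\le\delta$ and $|\nabla^s\tilde\delta|\le C_s\delta^{1-s}$. On $\Omega$ define
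\begin{equation}\label{eq:scales}
t=M-\log\tilde\delta,\qquad T=t^{3/2},\qquad
\la=e^{-T},\qquad h=e^{-2t},\qquad \rho=e^{-10t}.
\end{equation}
Then, for $s\ge1$,
\begin{equation}\label{eq:scale-bounds}
t\ge M,\qquad \delta^{-1}\le e^t,\qquad
|\nabla^st|\le C_s\delta^{-s},\qquad
|\nabla^s\la|\le C_s\la\, t^{s/2}\delta^{-s}.
\end{equation}
The parameter $M$ is always assumed large. Constants, including those implicit in $\lesssim$, are independent of $M$ and of the point. Any condition involving $\rho$ includes the condition $y\in\Omega$.

A quantity is \emph{negligible} if it is bounded by $C\la^ce^{Ct}$ for some $c,C>0$, and $\ep$ denotes any such quantity. Since $\la=\exp(-t^{3/2})$, we have $\sup\ep\to0$ as $M\to\infty$, and $\ep=O(\delta^s)$ for every $s$. Hence a function on $\C\times\Omega$ all of whose derivatives are negligible extends smoothly by zero to $\R^n$.

Fix a smooth $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[3/2,\infty)$, and put $\chi_s=\chi(r/s)$. The indices $a,b$ refer to the two real coordinates of $\zeta$, the index $j$ to those of $y$, and $i,l$ to all coordinates. Repeated indices are summed. For a map $v$ into $\sph$ we write $v_i=\partial_iv$, $\cD$ for the pulled-back connection, and $\tau(v)=\cD_iv_i$ for the Euclidean tension. A map or a complex function $f$ is \emph{symmetric} if
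\[
f(-\zeta,y)=-f(\zeta,y),\qquad f(\bz,y)=\overline{f(\zeta,y)}.
\]

\begin{theorem}\label{thm:repair}
Let $v:\R^n\setminus S_K\to\sph$ be smooth and symmetric. Suppose that $\tau(v)=0$ for $r\le\rho/2$, that $v=U_0$ for $r\ge3\rho/4$, and that $v-\zeta$ and all its derivatives are negligible for $r\ge\rho/20$. Then there is a smooth field of symmetric $2\times2$ matrices $H^{ab}$ on $\R^n$, vanishing off $\{\rho/5\le r\le2\rho\}$ and negligible with all its derivatives, such that
\begin{equation}\label{eq:repair}
\tau(v)+\cD_a(H^{ab}v_b)=0\qquad\text{on }\R^n\setminus S_K.
\end{equation}
Consequently $v$ is harmonic on $\R^n\setminus S_K$ for the metric
\begin{equation}\label{eq:metric}
g=(\det\ba)^{1/(n-2)}\ba^{-1},\qquad
\ba=I+\begin{pmatrix}H&0\\0&0\end{pmatrix}.
\end{equation}
\end{theorem}

\subsection{Symmetric tensors with prescribed divergence}
\begin{lemma}\label{lem:div}
Let $0<\rho<1/10$. Let $f$ be a smooth vector field on $\sph$, supported in $\{\rho/4<|w|<\rho\}$ and invariant under $w\mapsto-w$ and $w\mapsto\bar w$. There is a smooth symmetric tensor $\Sigma$, supported in the closure of this annulus, with $\Div\Sigma=f$. It depends linearly on $f$ and smoothly on $\rho$. Each derivative of $\Sigma$, including those in $\rho$, is bounded by a power of $1/\rho$ times a $C^s$ norm of $f$.
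\end{lemma}
\begin{proof}
Write $w=\tan(\varphi/2)e^{\ii\theta}$, $\mathsf s=\sin\varphi$ and $\mathsf c=\cos\varphi$. In the orthonormal polar frame the equation reads
\begin{equation}\label{eq:polar}
\partial_\varphi(\mathsf s^2\Sigma_{\varphi\theta})
=\mathsf s^2f_\theta-\mathsf s\,\partial_\theta\Sigma_{\theta\theta},
\qquad
\partial_\varphi(\mathsf s\Sigma_{\varphi\varphi})
=\mathsf sf_\varphi+\mathsf c\,\Sigma_{\theta\theta}-\partial_\theta\Sigma_{\varphi\theta}.
\end{equation}
Given $\Sigma_{\theta\theta}$, we integrate these equations outward from the inner circle. The solution has the required support if both right sides have zero integral in $\varphi$.

Put $m_1(\theta)=\int\mathsf s\,\Sigma_{\theta\theta}\dd\varphi$ and $m_2(\theta)=\int\mathsf c\,\Sigma_{\theta\theta}\dd\varphi$. When the first integral vanishes, integration by parts gives
\[
\int\Sigma_{\varphi\theta}\dd\varphi
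=\int\cot\varphi\;\partial_\varphi(\mathsf s^2\Sigma_{\varphi\theta})\dd\varphi
=\int\mathsf{sc}f_\theta\dd\varphi-m_2'.
\]
So the two conditions are
\[
m_1'=\int\mathsf s^2f_\theta\dd\varphi,\qquad
m_2''+m_2=\int(\mathsf{sc}\,\partial_\theta f_\theta-\mathsf sf_\varphi)\dd\varphi.
\]
The first has a unique periodic solution of mean zero, because $f_\theta$ is odd in $\theta$. The second has a unique $\pi$-periodic solution, because its right side is $\pi$-periodic.

To realize these moments, fix a nonzero bump function $\varpi\ge0$ supported in $(1,3/2)$, and take $\Sigma_{\theta\theta}=\varpi(\varphi/\rho)(n_1(\theta)\mathsf s+n_2(\theta)\mathsf c)$. The linear system for $n_1,n_2$ has determinant
\[
\frac12\iint\varpi(\varphi/\rho)\varpi(\varphi'/\rho)\sin^2(\varphi-\varphi')\dd\varphi\dd\varphi'\asymp\rho^4.
\]
Every step costs at most a power of $1/\rho$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:repair}}
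\begin{proof}
Fix $y\in\Omega$. On $\{r>\rho/10\}$ the map $v(\cdot,y)$ is a negligible perturbation of the identity, hence a diffeomorphism onto its image. Let $\Jac$ be its Jacobian with respect to the spherical area. The field $f=-(\tau(v)/\Jac)\circ v^{-1}$ satisfies the hypotheses of Lemma~\ref{lem:div}. With the resulting $\Sigma$, define $H$ by
\[
H^{ab}v_a\otimes v_b=\Jac\cdot\,\Sigma\circ v
\]
on $\{r>\rho/10\}$, and by zero elsewhere. For a test field $Y$ on the image, a change of variables gives
\[
\int\ip{\cD_a(H^{ab}v_b)}{Y\circ v}\dd\zeta
=-\int_{\sph}\ip{\Sigma}{\nabla Y}
=\int_{\sph}\ip fY
=-\int\ip{\tau(v)}{Y\circ v}\dd\zeta.
\]
This is \eqref{eq:repair}. All derivatives of $f$ in $(w,y)$ are negligible, and so are those of $H$. Thus $H$ extends smoothly by zero. Finally $\sqrt{\det g}\,g^{-1}=\ba$, so \eqref{eq:repair} is the harmonic map equation for $g$.
\end{proof}

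\section{Construction of the spherical map}\label{sec:construction}
We now construct a map satisfying the hypotheses of Theorem~\ref{thm:repair}. The main step is an exact solution in the tube. When differences of maps are differentiated in the next statement, $\sph$ is viewed in $\R^3$.

\begin{proposition}\label{prop:core}
There are a real function $\ell\in C^2(\Omega)$ and a symmetric function $\psi$ such that
\begin{equation}\label{eq:ansatz}
u=\frac{\zeta^2+\ell-\bz\psi}{\zeta+(\bz^2+\ell)\psi}
\end{equation}
is a smooth symmetric harmonic map on $\{r<\rho\}$ for the Euclidean metric. They satisfy
\begin{equation}\label{eq:core-a}
\tfrac12\la\le\ell\le2\la,\quad
|\nabla\ell|\lesssim\frac{\la t^{1/2}}\delta,\quad
|\nabla^2\ell|\lesssim\frac{\la t}{\delta^2},\quad
|\psi|+|\nabla_y\psi|+|\nabla_y^2\psi|\le\la.
\end{equation}
At each point $(\zeta,y_0)$ with $r\le3\rho/4$, putting $\sigma=(\ell^2+r^2)^{1/2}$,
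\begin{equation}\label{eq:core-b}
|\nabla^s(u-U_{\ell(y_0)})|\le C_s\la e^{2t}\sigma^{-s}\quad(s\ge0),
\qquad |\nabla\psi|\lesssim\la e^{2t}\sigma^{-1}.
\end{equation}
\end{proposition}

\subsection{The equation in a moving frame}
Let $\Phi=(P,Q)$ be a nowhere vanishing $\C^2$-valued function. The frame
\[
\mathbf R=\frac1{|\Phi|}\begin{pmatrix}P&-\bar Q\\Q&\bar P\end{pmatrix}
\]
gives a unitary trivialization of the pull-back of $T\sph$ by the map $P/Q$. In it, the differential of the map is $2B$ and the connection is $D=\mathrm d-2\ii A$, where
\[
A=\frac{\Im(\bar P\,\mathrm dP+\bar Q\,\mathrm dQ)}{|\Phi|^2},\qquad
B=\frac{P\,\mathrm dQ-Q\,\mathrm dP}{|\Phi|^2}.
\]
We take $\Phi=(\zeta^2+\ell(y),\zeta)$, so that $P/Q=U_\ell$. With $\widetilde Z=\zeta/|\Phi|^2$,
\begin{equation}\label{eq:AB}
\begin{gathered}
|\Phi|^2=\ell^2+r^2+2\ell\Re\zeta^2+r^4,\qquad
B=\frac{\ell-\zeta^2}{|\Phi|^2}\,\mathrm d\zeta-\widetilde Z\,\mathrm d\ell,\\
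A=\frac{\Im\bigl((\bz+2\zeta(\bz^2+\ell))\,\mathrm d\zeta\bigr)-\Im(\zeta^2)\,\mathrm d\ell}{|\Phi|^2}.
\end{gathered}
\end{equation}
The map \eqref{eq:ansatz} is represented by the vector $\mathbf R(1,\psi)^{\mathsf T}$. Applying the same formulas to this vector gives $\mathrm du=2\Gamma/(1+|\psi|^2)$ and $\cD=\mathrm d-2\ii A'$, where
\begin{equation}\label{eq:frame}
\Gamma=B+D\psi+\bar B\psi^2,\qquad
A'=A+\frac{\Im(\bar\psi D\psi+2\bar\psi B)}{1+|\psi|^2}.
\end{equation}
Hence $\frac12(1+|\psi|^2)\tau(u)$ equals
\begin{equation}\label{eq:E}
\cE=D_i\Gamma_i-\frac{2(\bar\psi D_i\psi+\bar\psi B_i-\psi\bar B_i)}{1+|\psi|^2}\,\Gamma_i.
\end{equation}
Since $U_\ell$ is holomorphic in $\zeta$, we have $D_aB_a=0$ and $B_aB_a=0$. Expanding \eqref{eq:E} therefore gives
\begin{equation}\label{eq:expansion}
\cE=\Delta_y\psi+\widetilde J\psi-\widetilde Z\Delta\ell+\cR_0+\cR_1+\cR_2,
\qquad \widetilde J=D_aD_a+2B_a\bar B_a.
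\end{equation}
Here
\begin{align*}
\cR_0&=D_jB_j+\widetilde Z\Delta\ell
=-\bigl(\partial_\ell\widetilde Z+2\ii\widetilde Z\,|\Phi|^{-2}\Im\zeta^2\bigr)|\nabla\ell|^2,\\
\cR_1&=-4\ii A_j\partial_j\psi-(2\ii\,\partial_jA_j+4A_jA_j-2B_j\bar B_j)\psi-2B_jB_j\bar\psi.
\end{align*}
The remainder $\cR_2$ is a finite sum of terms, each a smooth function of $\psi$ times an expression of one of the forms
\begin{equation}\label{eq:R2}
\psi\,\nabla\psi\,\nabla\psi,\qquad
\mathsf A\,\psi\,\nabla\psi,\qquad
\mathsf A\mathsf A\,\psi\psi,\qquad
(\partial_iB_i)\psi\psi,
\end{equation}
up to conjugation of factors, where $\mathsf A$ is a component of $A$ or $B$. If $\psi$ is symmetric, so are $u$ and $\cE$.

\subsection{The model operator}
In this subsection $0<10\mu\le R\le1$ are constants, $L=\log(1/\mu)$ and $\sigma=(\mu^2+r^2)^{1/2}$. Norms are those of $L^2(\D_R)$, where $\D_R=\{r<R\}\subset\C$. For the pure bubble $\Phi=(\mu,\zeta)$, the counterparts of $A$, $\widetilde Z$, $D_\bz$ and $\widetilde J$ are
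\begin{gather*}
A^\mu=\sigma^{-2}\Im(\bz\,\mathrm d\zeta),\qquad Z=\sigma^{-2}\zeta,\qquad
\bar D\xi=\sigma^{-2}\bar\partial(\sigma^2\xi),\\
J\xi=(\partial_a-2\ii A^\mu_a)(\partial_a-2\ii A^\mu_a)\xi+4\mu^2\sigma^{-4}\xi
=4\sigma^2\partial(\sigma^{-2}\bar D\xi).
\end{gather*}
Thus $JZ=0$, and $-\int\bar\xi J\xi=4\norm{\bar D\xi}^2$ for $\xi\in H^2\cap H_0^1(\D_R)$. The two-dimensional Hardy inequality, with weight $(r\log(eR/r))^{-2}$, implies
\begin{equation}\label{eq:log-hardy}
\norm{w/\sigma}\lesssim L\bigl(\norm{\nabla w}+R^{-1}\norm w\bigr)
\qquad(w\in H^1(\D_R)).
\end{equation}

\begin{lemma}\label{lem:dbar}
Let $s\in\{1,2,3\}$ and $f\in H^1_0(\D_R)$. There is a holomorphic polynomial $\Pi$ of degree less than $s$ with
\[
\norm{\sigma^{-s-1}(f-\Pi)}\lesssim L\norm{\sigma^{-s}\bar\partial f}.
\]
The map $f\mapsto\Pi$ is linear and commutes with $f\mapsto f(-\zeta)$ and $f\mapsto\overline{f(\bz)}$.
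\end{lemma}
\begin{proof}
Let $\cC$ be convolution with $1/(\pi\zeta)$, so that $\bar\partial\cC f_0=f_0$. If $f_0$ is supported in $\D_{R'}$, then
\[
\norm{\nabla\cC f_0}_{L^2(\C)}+\frac{\norm{\cC f_0}_{L^2(\D_{2R'})}}{R'}\lesssim\norm{f_0},
\qquad |\cC f_0|\lesssim\frac{R'}r\norm{f_0}\quad(r\ge2R').
\]
Put $f_1=1_{\D_\mu}\bar\partial f$ and $f_2=\zeta^{-s}(\bar\partial f-f_1)$. The function $\Pi=f-\cC f_1-\zeta^s\cC f_2$ is entire and $O(r^{s-1})$ at infinity, so it is a polynomial of degree less than $s$. The bounds above give $\norm{\sigma^{-s-1}\cC f_1}\lesssim\mu^{-s}\norm{f_1}$. Together with \eqref{eq:log-hardy} they also give $\norm{\sigma^{-1}\cC f_2}\lesssim L\norm{f_2}$. The symmetry statement is clear from the formula for $\Pi$.
\end{proof}

Let $\beta(\xi)=\int_{\D_\mu}\xi\bar Z\big/\int_{\D_\mu}|Z|^2$. Then $\beta(Z)=1$ and $|\beta(\xi)|\lesssim\norm\xi_{L^2(\D_\mu)}$.

\begin{lemma}\label{lem:slice}
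Let $\xi\in H^2\cap H^1_0(\D_R)$ be odd, and put $\xi'=\xi-\beta(\xi)Z$. Then
\begin{gather}
\norm\xi\lesssim LR\norm{\bar D\xi}\lesssim L^2R^2\norm{J\xi},\label{eq:gap}\\
\norm{\sigma^{-2}\xi'}+\norm{\sigma^{-1}\nabla\xi'}_{L^2(\D_{R/2})}
+\norm{\nabla^2\xi'}_{L^2(\D_{R/2})}\lesssim L^3\norm{J\xi}.\label{eq:slice-H2}
\end{gather}
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:dbar} to $f=\sigma^2\xi$ with $s=1$. The polynomial is an odd constant, hence zero. This gives the first inequality in \eqref{eq:gap}. The second follows from $4\norm{\bar D\xi}^2\le\norm\xi\norm{J\xi}$.

Put $G=\sigma^{-2}\bar D\xi$, so that $4\sigma^2\partial G=J\xi$. Recall that $\norm{\nabla w}=2\norm{\partial w}$ for $w\in H_0^1$. For $w=\chi_{R/2}\bz^2G$ we obtain
\[
\norm{\nabla w}\lesssim\norm{J\xi}+R^{-1}\norm{\bar D\xi}\lesssim L\norm{J\xi}.
\]
By \eqref{eq:log-hardy}, and by \eqref{eq:gap} on $\{r\ge R/2\}$, it follows that $\norm{\sigma G}_{L^2(r\ge\mu)}\lesssim L^2\norm{J\xi}$. Poincar\'e's inequality for $w=\chi_\mu G$ gives
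\[
\norm{\sigma G}_{L^2(\D_\mu)}\lesssim\norm{J\xi}+\norm{\sigma G}_{L^2(r\ge\mu)}.
\]
Hence $\norm{\sigma^{-1}\bar D\xi}\lesssim L^2\norm{J\xi}$.

Now use Lemma~\ref{lem:dbar} with $s=3$. The polynomial is odd, so it equals $\beta'\zeta$, and $\norm{\sigma^{-2}(\xi-\beta'Z)}\lesssim L^3\norm{J\xi}$. We may replace $\beta'$ by $\beta(\xi)$, because
\[
|\beta(\xi)-\beta'|\lesssim\mu^2\norm{\sigma^{-2}(\xi-\beta'Z)},
\qquad\norm{\sigma^{-2}Z}\lesssim\mu^{-2}.
\]
Finally, $J\xi'=J\xi$, and the first- and zeroth-order coefficients of $J$ are $O(\sigma^{-1})$ and $O(\sigma^{-2})$. Summing interior $H^2$ estimates over discs of radius $\sigma/10$ proves \eqref{eq:slice-H2}.
\end{proof}

\begin{lemma}\label{lem:model}
There is a linear operator, commuting with derivatives in $y$, that assigns to each symmetric $F\in L^2(\D_R\times\R^k)$ a real function $\nu(y)$ and a symmetric function $\psi$ supported in $\D_{R/2}\times\R^k$, such that
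\[
\Delta_y\psi+J\psi-Z\Delta\nu=F\quad\text{on }\D_{R/4}\times\R^k,
\]
\[
\norm{\nabla^s\nu}_{L^2(\R^k)}+\norm{\nabla^s\psi}_{L^2(\R^n)}
\lesssim L^3R^{2-s}\norm F_{L^2}\qquad(s=0,1,2).
\]
\end{lemma}
\begin{proof}
On odd functions with Dirichlet boundary values, $-J$ is self-adjoint, and $-J\ge c(LR)^{-2}$ by \eqref{eq:gap}. The Fourier transform in $y$ and the spectral theorem give a unique odd solution of $\Delta_y\xi+J\xi=F$. It is symmetric and satisfies
\[
\norm{J\xi}_{L^2}\le\norm F_{L^2},\qquad
\norm{\nabla_y^s\xi}_{L^2}\lesssim(LR)^{2-s}\norm F_{L^2}\quad(s=0,1,2).
\]
Put $\nu=-\beta(\xi)$ and $\psi=\chi_{R/4}(\xi+\nu Z)$. The equation holds because $JZ=0$, and the bounds on $\nu$ follow from those on $\xi$. We bound $\nabla_\zeta^2\psi$ by \eqref{eq:slice-H2}, and $\nabla_y^2\psi$ using $\norm Z\lesssim L^{1/2}$. Then $\norm{\nabla^2\psi}_{L^2}=\norm{\Delta\psi}_{L^2}$ and Poincar\'e's inequality in $\zeta$ give the rest.
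\end{proof}

\subsection{The nonlinear problem}
Write $X\preceq Y$ for $X\le CT^CY$. For $p\in\Omega$ let $V_p\subset\Omega$ be the ball of radius $h(p)$ about $p$. By \eqref{eq:scale-bounds}, on the concentric ball $10V_p$ each of $\la,h,\rho,e^t$ differs from its value at $p$ by a relative error $\preceq e^{-t}$. Fix $m=k+6$ and put
\[
\norm F_p^2=h(p)^{-k}\sum_{|\alpha|\le m}h(p)^{2|\alpha|}
\int_{V_p}\norm{\partial_y^\alpha F}_{L^2(\C)}^2\dd y.
\]
For functions of $y$ alone, replace the $L^2(\C)$ norm by the absolute value. Let $\mathcal B$ be the set of symmetric functions $F$ on $\C\times\Omega$ that vanish for $r>2\rho$ and satisfy
\[
\norm F_p\le\la(p)e^{3t(p)}\qquad\text{for all }p\in\Omega.
\]

Choose a maximal set $\mathcal P\subset\Omega$ for which the balls $\frac15V_q$, $q\in\mathcal P$, are disjoint. The balls $\frac12V_q$ cover $\Omega$, and the balls $10V_q$ have bounded overlap. Take a partition of unity $\theta_q\in C_c^\infty(V_q)$, and functions $\tilde\theta_q\in C_c^\infty(2V_q)$ equal to $1$ on $V_q$, with derivatives of order $s$ bounded by $C_sh(q)^{-s}$.

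For $F\in\mathcal B$, let $(\nu_q,\psi_q)$ be given by Lemma~\ref{lem:model} with source $\theta_qF$, $\mu=\la(q)$ and $R=12\rho(q)$. Write $J_q,Z_q$ for the corresponding $J,Z$. Set
\begin{equation}\label{eq:parametrix}
\nu=\sum_q\tilde\theta_q\nu_q,\qquad
\psi=\sum_q\tilde\theta_q\psi_q,\qquad \ell=\la+\nu,
\end{equation}
and let $\cE(F)$ be the resulting expression \eqref{eq:E}.

\begin{lemma}\label{lem:nonlinear}
For $F\in\mathcal B$, the functions $\ell,\psi$ satisfy \eqref{eq:core-a}, and
\[
\norm{\chi_\rho(F-\cE(F))}_p\preceq\la(p)e^{2t(p)}\qquad(p\in\Omega).
\]
\end{lemma}
\begin{proof}
Fix $p$, evaluate $t,T,h,\rho$ at $p$, and put $\mu=\la(p)$ and $\sigma=(\mu^2+r^2)^{1/2}$. Only boundedly many $q$ contribute over $V_p$. Lemma~\ref{lem:model} gives
\begin{equation}\label{eq:sizes}
\norm{\nabla^s\nu}_p+\norm{\nabla^s\psi}_p\preceq\rho^{2-s}\mu e^{3t}\qquad(s=0,1,2),
\end{equation}
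and the same for each contributing $\nu_q,\psi_q$. On every slice, $\psi$ is odd and supported in $\D_{7\rho}$. So Sobolev's inequality, \eqref{eq:log-hardy} and Poincar\'e's inequality on circles give
\begin{equation}\label{eq:embedding}
\rho^{-1}\norm\psi_{L^\infty(\C)}+\norm{\nabla\psi}_{L^4(\C)}
+\norm{\sigma^{-1}\nabla\psi}_{L^2(\C)}+\norm{\sigma^{-2}\psi}_{L^2(\C)}
\preceq\norm{\nabla^2\psi}_{L^2(\C)}.
\end{equation}
The same holds for $\psi_q$ and for $y$-derivatives. Since $m-2>k/2$, the Sobolev embedding in $y$ yields, for $s\le2$,
\[
|\nabla^s\nu|\preceq h^{-s}\mu e^{-17t},\qquad
|\nabla_y^s\psi|\preceq h^{-s}\mu e^{-7t}.
\]
With \eqref{eq:scale-bounds}, this proves \eqref{eq:core-a}.

\emph{Coefficients.} For the rest of the proof all functions are restricted to $\D_{3\rho}\times V_p$. For a weight $w(\zeta)>0$, write $f=\cO(w)$ if
\[
h^{-k}\sum_{|\alpha|\le m}h^{2|\alpha|}\int_{V_p}\sup_{\D_{3\rho}}|w^{-1}\partial_y^\alpha f|^2\dd y\preceq1.
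\]
In each term of Leibniz's formula at most one factor carries more than $m/2$ derivatives. Since $m>k$, the other factors are bounded uniformly in $y$ by the Sobolev embedding. Therefore
\[
\cO(w)\cO(w')=\cO(ww'),\qquad \norm{\cO(w)f}_p\preceq\norm{wf}_p,
\]
and a smooth function of a quantity $\cO(e^{-t})$ differs from its value at zero by $\cO(e^{-t})$.

By \eqref{eq:scale-bounds}, \eqref{eq:sizes} and \eqref{eq:embedding},
\begin{gather*}
\ell=\mu(1+\cO(e^{-t})),\qquad \nabla\ell=\cO(\mu e^t),\qquad \psi=\cO(\mu),\\
\nabla^2\la=\cO(\mu e^{2t}),\qquad \nabla^2\ell=\cO(\mu e^{3t}).
\end{gather*}
The formulas \eqref{eq:AB} then give $|\Phi|^2=\sigma^2(1+\cO(e^{-t}))$ and
\begin{gather*}
\widetilde Z-Z_q=\cO(e^{-t}\sigma^{-1}),\qquad
\widetilde J-J_q=\cO(e^{-t}\sigma^{-1})\nabla_\zeta+\cO(e^{-t}\sigma^{-2}),\\
A_j,B_j=\cO(e^t),\qquad \partial_jA_j,\partial_jB_j=\cO(e^{3t}),\qquad
\mathsf A=\cO(\sigma^{-1}),\qquad \partial_iB_i=\cO(\sigma^{-2}).
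\end{gather*}

\emph{Linear terms.} On the support of $\chi_\rho$,
\begin{align*}
\Delta_y\psi+\widetilde J\psi-\widetilde Z\Delta\nu-F
&=\sum_q\tilde\theta_q\bigl((\widetilde J-J_q)\psi_q-(\widetilde Z-Z_q)\Delta\nu_q\bigr)\\
&\quad+\sum_q\bigl([\Delta_y,\tilde\theta_q]\psi_q-\widetilde Z[\Delta_y,\tilde\theta_q]\nu_q\bigr).
\end{align*}
We have $\norm{\sigma^{-1}}_{L^2(\D_{3\rho})}\preceq1$. By \eqref{eq:sizes} and \eqref{eq:embedding}, the first sum has norm $\preceq e^{-t}\mu e^{3t}$ and the second has norm $\preceq h^{-1}\rho\,\mu e^{3t}$.

\emph{Remaining terms.} Since $\widetilde Z\Delta\la=\cO(\mu e^{2t}\sigma^{-1})$ and $\cR_0=\cO(\mu^2e^{2t}\sigma^{-2})$, both have norm $\preceq\mu e^{2t}$. Next,
\[
\norm{\cR_1}_p\preceq e^{3t}(\norm{\nabla\psi}_p+\norm\psi_p)\preceq\mu e^{-4t}.
\]
Each term in \eqref{eq:R2} contains an undifferentiated factor $\psi=\cO(\mu)$. Using the $L^4$ bound in \eqref{eq:embedding} for the first type of term, and the weighted bounds for the others,
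\[
\norm{\cR_2}_p\preceq\mu\bigl(\norm{\nabla^2\psi}_p^2+\norm{\nabla^2\psi}_p\bigr)\preceq\mu^2e^{3t}.
\]
Since $\chi_\rho=\cO(1)$, the lemma follows from \eqref{eq:expansion}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:core} and the cutoff}
We use the following standard fact \cite{HKW,GH}. A weakly harmonic map from the unit ball into a sufficiently small ball of $\sph$ is smooth, and its derivatives on the half ball are bounded by constants depending only on $n$ and the order.

\begin{proof}[Proof of Proposition~\ref{prop:core}]
By Lemma~\ref{lem:nonlinear}, the map $F\mapsto\chi_\rho(F-\cE(F))$ sends $\mathcal B$ into itself for large $M$. The set $\mathcal B$ is convex, and it is compact and metrizable in the weak topology of $L^2_{\mathrm{loc}}(\C\times\Omega)$.

If a sequence converges in $\mathcal B$, the corresponding functions $\ell$ converge in $C^2_{\mathrm{loc}}$. The functions $\psi$ are bounded and converge weakly in $H^2_{\mathrm{loc}}$, hence strongly in $H^1_{\mathrm{loc}}$. By \eqref{eq:expansion}, $\cE$ converges in distributions. Our map is therefore continuous, and the Schauder--Tychonoff theorem gives a fixed point.

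At the fixed point, $\cE=0$ on $\{r<\rho\}$. There $u$ is continuous, belongs to $H^2_{\mathrm{loc}}$ and is harmonic, so it is smooth.

To prove \eqref{eq:core-b}, put $U=U_{\ell(y_0)}$ and work on the ball of radius $c\sigma$ about $(\zeta,y_0)$. On this ball $|\nabla^sU|\le C_s\sigma^{-s}$ and $|\partial_\ell U_\ell|\lesssim\sigma^{-1}$. By \eqref{eq:core-a},
\[
|u-U|\lesssim\sup|\psi|+\sup|\nabla\ell|\lesssim\la e^{2t}.
\]
For small $c$ the image of $u$ is thus small, so $|\nabla^su|\le C_s\sigma^{-s}$ on the half ball. The difference $w=u-U$ solves the linear system
\[
\Delta w=-|\nabla u|^2w-\ip{\nabla(u+U)}{\nabla w}U.
\]
Interior estimates give the first bound in \eqref{eq:core-b}. The second follows, since $\psi$ is a stereographic coordinate of $\mathbf R^{-1}u$ and $|\nabla\mathbf R|\lesssim\sigma^{-1}$.
\end{proof}

Using the affine coordinate of $\sph$ in the middle region, define
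\begin{equation}\label{eq:v}
v=\begin{cases}
u,&r\le\rho/2,\\
\zeta+\chi_{\rho/2}(u-\zeta),&\rho/2\le r\le3\rho/4,\\
U_0,&\text{elsewhere}.
\end{cases}
\end{equation}
Since $\rho(y)\to0$ as $y\to K$, this map is smooth off $S_K$. By \eqref{eq:core-b} and $U_\ell-\zeta=\ell/\zeta$, it satisfies all the hypotheses of Theorem~\ref{thm:repair}. Let $H$ and $g$ be given by that theorem.

\section{Verification of the construction}\label{sec:verification}
It remains to understand $v$ across $S_K$ and to estimate its second variation. For $\ba=I$, or $\ba$ as in \eqref{eq:metric}, the inner variation of $\int\ba^{il}\ip{v_i}{v_l}$ along a vector field $X$ has integrand
\[
\mathcal I(X)=2\ba^{il}\ip{v_i}{\mathrm dv(\partial_lX)}-\Div(\ba^{il}X)\ip{v_i}{v_l}.
\]
For a section $\xi$ of $v^*T\sph$, the Euclidean index form is
\[
Q_0(\xi)=\int|\cD\xi|^2-\sum_i|v_i\wedge\xi|^2.
\]
We write $v_\bz=\frac12(v_1+\ii v_2)$ and $\cD_\bz=\frac12(\cD_1+\ii\cD_2)$, and similarly $v_\zeta$ and $\cD_\zeta$. In this section constants may also depend on $R_0$ and $C_K$.

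\begin{proposition}\label{prop:verification}
The map \eqref{eq:v} has the following properties.
\begin{enumerate}
\item It belongs to $W^{1,2}_{\mathrm{loc}}(\R^n,\sph)$, with local energy bounds independent of $M$. Its essential range on any neighborhood of a point of $S_K$ is all of $\sph$.
\item For both choices of $\ba$ and all $X\in C_c^\infty(\R^n,\R^n)$,
\begin{equation}\label{eq:inner}
\int\mathcal I(X)=-2\int_{\R^n\setminus S_K}\ip{\cD_i(\ba^{il}v_l)}{\mathrm dv(X)}.
\end{equation}
\item If $K$ satisfies \eqref{eq:hardy}, then every smooth section $\xi$ with compact support in $(\C\times B^k_{R_0})\setminus S_K$ satisfies
\begin{equation}\label{eq:coercive}
Q_0(\xi)\gtrsim\int|\xi|^2+\int_{r\ge\rho/10}|\cD_\bz\xi|^2.
\end{equation}
\end{enumerate}
\end{proposition}

From now on the model quantities $\sigma,Z,A^\mu,\bar D$ are taken with $\mu=\ell(y)$. On $\{r\le\rho/2\}$ we regard sections as complex functions, using the frame of \eqref{eq:frame}. There \eqref{eq:AB}, \eqref{eq:frame} and Proposition~\ref{prop:core} give
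\begin{equation}\label{eq:pointwise}
\begin{gathered}
v_\zeta=2\ell\sigma^{-2}+O(1+\la e^{2t}\sigma^{-1}),\qquad
|v_\bz|\lesssim\la e^{2t}\sigma^{-1},\qquad
|\nabla_yv|\lesssim\la t^{1/2}\delta^{-1}\sigma^{-1},\\
|A'_a-A^\mu_a|\lesssim1,\qquad |A'_j|\le\ep,\qquad
|\cD_jv_a|\lesssim\la e^{2t}\sigma^{-2}.
\end{gathered}
\end{equation}

\subsection{Energy, singularities and inner variations}
\begin{proof}[Proof of Proposition~\ref{prop:verification}\textup{(i)} and \textup{(ii)}]
Integrating \eqref{eq:pointwise} over a slice gives
\begin{equation}\label{eq:slice-energy}
\int_{\D_{\rho/2}}|\nabla v|^2\dd\zeta=8\pi+O(\rho^2),\qquad
\int_\C|\nabla_yv||\nabla v|\dd\zeta\le\ep.
\end{equation}
Outside $\D_{\rho/2}$, the map $v$ is a negligible perturbation of $U_0$. So the energy on slices is uniformly bounded. The plane $\{\zeta=0\}$ has zero $2$-capacity, and therefore $v\in W^{1,2}_{\mathrm{loc}}$.

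Let $y_0\in K$ and $z\in\C$. The set $\Omega$ is dense, and as $y\to y_0$ in $\Omega$ we have $v(\ell(y)z,y)\to1/z$. The points $(\ell(y)z,y)$ are regular and tend to $(0,y_0)$. This proves (i).

Identity \eqref{eq:inner} holds for fields supported off $S_K$. Apply it to $\eta_sX$, where $\eta_s(y)=1-\chi(\tilde\delta(y)/s)$. The only extra term is $\int\nabla\eta_s\cdot\Theta\dd y$, where
\[
\Theta^j(y)=\int_\C\bigl(2\ip{v_j}{\mathrm dv(X)}-X^j\ba^{il}\ip{v_i}{v_l}\bigr)\dd\zeta.
\]
By \eqref{eq:slice-energy}, $|\Theta-\Theta_0|\le C_X\rho\le C_X\delta$, where
\[
\Theta_0^j(y)=-8\pi X^j(0,y)-\int_\C X^j|\nabla U_0|^2\dd\zeta
\]
is smooth and compactly supported in $\R^k$. We have $|\nabla\eta_s|\lesssim1/\delta$, and $\nabla\eta_s$ vanishes off $\{0<\delta\le Cs\}$. So the contribution of $\Theta-\Theta_0$ tends to zero with $s$. Since $K$ is null, $\eta_s\to1$ almost everywhere, and
\[
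\int\nabla\eta_s\cdot\Theta_0=-\int\eta_s\Div\Theta_0\longrightarrow-\int_{\R^k}\Div\Theta_0=0.
\]
Dominated convergence in the other terms proves (ii).
\end{proof}

\subsection{The index form on slices}
In the rest of this section, unlabelled norms are $L^2$ norms on a slice. Integration by parts on each slice gives
\begin{equation}\label{eq:bochner}
\norm{\cD_1\xi}^2+\norm{\cD_2\xi}^2
=4\norm{\cD_\bz\xi}^2+\int_\C(|v_\zeta|^2-|v_\bz|^2)|\xi|^2\dd\zeta.
\end{equation}
Also $\sum_a|v_a\wedge\xi|^2=(|v_\zeta|^2+|v_\bz|^2)|\xi|^2-2\Re(v_\zeta v_\bz\bar\xi^2)$. Hence
\begin{equation}\label{eq:Q-lower}
Q_0(\xi)\ge\int4|\cD_\bz\xi|^2+|\cD_y\xi|^2-W|\xi|^2,\qquad
W=2|v_\bz|(|v_\zeta|+|v_\bz|)+|\nabla_yv|^2.
\end{equation}

\begin{lemma}\label{lem:W}
The potential $W$ vanishes for $r\ge3\rho/4$ and satisfies
\[
W\le\ep\sigma^{-2},\qquad
\int_{\D_{\rho/4}}W\sigma^{-2}\dd\zeta\lesssim t\delta^{-2}.
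\]
\end{lemma}
\begin{proof}
The pointwise statements follow from \eqref{eq:v} and \eqref{eq:pointwise}. So does the integral bound for the term $|\nabla_yv|^2$. The other term needs a sharper estimate of $v_\bz$.

On $\{r\le\rho/2\}$ the harmonic map equation reads $4\cD_\zeta v_\bz=-\cD_jv_j$. Up to a bounded factor, $\cD_jv_j$ is the part of \eqref{eq:E} with $i=j$. In that part,
\[
|D_jB_j|\lesssim\bigl(|\nabla^2\ell|+|\nabla\ell|^2/\la\bigr)\sigma^{-1}.
\]
Every other term contains $\psi$, $\nabla_y\psi$ or $\nabla_y^2\psi$, and is $O(\la e^{4t})$ by \eqref{eq:core-a}. Thus
\begin{equation}\label{eq:q-equation}
|\cD_\zeta v_\bz|\lesssim\la t\delta^{-2}\sigma^{-1}.
\end{equation}

For compactly supported $w$ we have $\norm{r^{-1/2}w}\le4\norm{r^{1/2}\partial w}$. Indeed, the $s$th angular Fourier coefficient satisfies
\[
\int_0^\infty|w_s'+sw_s/r|^2r^2\dd r
=\int_0^\infty\bigl(r^2|w_s'|^2+(s^2-s)|w_s|^2\bigr)\dd r
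\ge\frac14\int_0^\infty|w_s|^2\dd r.
\]
Apply this to $w=G$ and $w=\bz G$, where $G=\sigma^{-2}\chi_{\rho/4}v_\bz$. Since $\sigma\le r+\ell^2/r$, we obtain $\norm{\sigma^{1/2}G}\lesssim\norm{\sigma^{3/2}\partial G}$. By \eqref{eq:pointwise}, $\cD_\zeta=\sigma^2\partial\sigma^{-2}+O(1)$. With \eqref{eq:q-equation}, this gives
\[
\norm{\sigma^{1/2}G}\lesssim\la t\delta^{-2}\norm{\sigma^{-3/2}}+\norm{\sigma^{3/2}G}+\la e^{Ct}.
\]
The middle term is absorbed because $\sigma\lesssim\rho$. Therefore $\norm{\sigma^{-3/2}v_\bz}_{L^2(\D_{\rho/4})}\lesssim\la^{1/2}t\delta^{-2}$. On the other hand $|v_\zeta|+|v_\bz|\lesssim1+\la\sigma^{-2}$, and $\norm{\sigma^{-1/2}(1+\la\sigma^{-2})}_{L^2(\D_{\rho/4})}\lesssim\la^{-1/2}$. The Cauchy--Schwarz inequality finishes the proof.
\end{proof}

For $y\in\Omega$ put
\[
\cN(\xi)^2=\norm{\cD_\bz\xi}^2+\norm{\cD_y\xi}^2+\norm\xi^2.
\]
Apply Lemma~\ref{lem:dbar} to $f=\sigma^2\chi_{\rho/4}\xi$, with $s=2$ and $R=\rho/2$. Since $\cD_\bz=\bar D+O(1)$, we obtain complex numbers $\alpha(y),\beta(y)$ such that on $\D_{\rho/4}$
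\begin{equation}\label{eq:decomposition}
\xi=\alpha\ell\sigma^{-2}+\beta Z+\xi',\qquad
\norm{\xi'/\sigma}_{L^2(\D_{\rho/4})}\lesssim e^{Ct}\cN(\xi).
\end{equation}
If $\xi$ is supported in $\C\times B^k_{R_0}$, then Kato's and Poincar\'e's inequalities in $y$ give
\begin{equation}\label{eq:poincare}
\int\cN(\xi)^2\dd y\lesssim\int|\cD_\bz\xi|^2+|\cD_y\xi|^2.
\end{equation}

The two symmetries of $v$ act on sections and preserve both sides of \eqref{eq:coercive}. It therefore suffices to prove \eqref{eq:coercive} on their four joint eigenspaces. On $\{r\le\rho/2\}$, a section in such an eigenspace is odd or even in $\zeta$ and satisfies $\xi(\bz,y)=\pm\overline{\xi(\zeta,y)}$.

\subsection{Variations of the scale}
\begin{proof}[Proof of \eqref{eq:coercive} for odd sections]
Here $\alpha=0$ in \eqref{eq:decomposition}. Writing $\cN=\cN(\xi)$, Lemma~\ref{lem:W} gives
\begin{equation}\label{eq:odd-W}
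\int_\C W|\xi|^2\dd\zeta\lesssim t\delta^{-2}|\beta|^2+\ep\cN^2.
\end{equation}
We recover $\beta$ by averaging over many radii. Fix $\varpi\in C_c^\infty((\frac14,\frac12))$ with integral one, and put
\[
\omega=\frac1{2\pi T\zeta}\,\varpi\Bigl(\frac{\log(1/r)}T\Bigr),\qquad
\tilde\beta(y)=\int_\C\xi\omega\dd\zeta.
\]
The weight $\omega$ is supported in $\la^{1/2}\le r\le\la^{1/4}<\rho/4$. Since $\xi$ vanishes near $S_K$, we have $\tilde\beta\in C_c^1(\Omega\cap B_{R_0}^k)$. Using $|\nabla T|\lesssim T/(t\delta)$, direct integration gives
\[
\int Z\omega=1+O(\la),\quad
\norm\omega\lesssim T^{-1/2},\quad
\int|Z\nabla_y\omega|\lesssim\frac1{t\delta},\quad
\norm{\sigma\omega}+\norm{\sigma\nabla_y\omega}\le\ep.
\]
By \eqref{eq:decomposition} and $|A_j'|\le\ep$, it follows that
\[
|\beta|\le2|\tilde\beta|+\ep\cN,\qquad
|\nabla(T^{1/2}\tilde\beta)|\lesssim\cN+\frac{T^{1/2}|\tilde\beta|}{t\delta}.
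\]
Apply \eqref{eq:hardy} and Poincar\'e's inequality to $T^{1/2}\tilde\beta$. Since $t\ge M$, the last term is absorbed, and
\[
\int T\delta^{-2}|\tilde\beta|^2\dd y\lesssim\int\cN^2\dd y.
\]
Because $t\le M^{-1/2}T$, \eqref{eq:odd-W} now gives $\int W|\xi|^2\lesssim M^{-1/2}\int\cN^2\dd y$. For large $M$, \eqref{eq:Q-lower} and \eqref{eq:poincare} yield $Q_0(\xi)\gtrsim\int\cN^2\dd y$, which implies \eqref{eq:coercive}.
\end{proof}

\subsection{Translations}
\begin{proof}[Proof of \eqref{eq:coercive} for even sections]
The fields $v_1$ and $v_2$ are even and lie in different eigenspaces. Let $X=v_a$ be the one in the eigenspace of $\xi$, and put $e_1=1$, $e_2=\ii$. By \eqref{eq:pointwise}, $\norm X\lesssim1$, and $X=2e_a\ell\sigma^{-2}+O(e^{2t})$ on $\D_{2\la}$. Define a real function $\phi\in C_c^\infty(\Omega\cap B_{R_0}^k)$ and a section $\eta$ by
\begin{equation}\label{eq:orthogonal}
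\xi=\phi X+\eta,\qquad \int_\C\chi_\la\ip\eta X\dd\zeta=0.
\end{equation}
For large $r$ we have $\eta=-\phi\,\partial_aU_0$, which decays fast enough to justify the integrations by parts. Write $\cN=\cN(\eta)$.

In the decomposition \eqref{eq:decomposition} of $\eta$, symmetry gives $\beta=0$ and $\alpha\in e_a\R$. Then \eqref{eq:orthogonal} gives $|\alpha|\lesssim\la\norm{\eta'/\sigma}$. Since $\norm{\ell\sigma^{-3}}\lesssim\la^{-1}$, we conclude that
\begin{equation}\label{eq:eta}
\norm{\eta/\sigma}\lesssim e^{Ct}\cN.
\end{equation}

The Jacobi operator of $v$ sends $X$ to $\cD_a\tau(v)$, which is negligible and supported in $\{\rho/2\le r\le3\rho/4\}$. Integration by parts gives the identity
\begin{align*}
Q_0(\xi)=Q_0(\eta)&+\int|\nabla\phi|^2|X|^2
+2\,\partial_j\phi\,\bigl(\ip X{\cD_j\eta}-\ip{\cD_jX}\eta\bigr)\\
&-\int\ip{\cD_a\tau(v)}{\phi^2X+2\phi\eta}.
\end{align*}
By \eqref{eq:pointwise}, $\norm{\sigma\cD_yX}\le\ep$. Put $Y_j=\partial_j\phi\,X+\cD_j\eta$. Using \eqref{eq:Q-lower} for $\eta$, the bound $W\le\ep\sigma^{-2}$ and \eqref{eq:eta}, we find
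\begin{equation}\label{eq:even-lower}
Q_0(\xi)\ge\int\Bigl(\norm Y^2+4\norm{\cD_\bz\eta}^2
-\ep\bigl(\cN^2+\phi^2+|\nabla\phi|^2\bigr)\Bigr)\dd y.
\end{equation}

Now differentiate the orthogonality in \eqref{eq:orthogonal}. Since $|\cD_y(\chi_\la X)|\lesssim e^{2t}/\la$, \eqref{eq:eta} gives
\[
\Bigl|\int_\C\chi_\la\ip{\cD_j\eta}X\dd\zeta\Bigr|
\lesssim e^{2t}\norm\eta_{L^2(\D_{2\la})}\le\ep\cN.
\]
Pairing $Y_j$ with $\chi_\la X$ therefore yields $|\nabla\phi|+\norm{\cD_y\eta}\lesssim\norm Y+\ep\cN$. Combine this with \eqref{eq:even-lower}, with \eqref{eq:poincare} for $\eta$, and with Poincar\'e's inequality for $\phi$. For large $M$ we get
\[
Q_0(\xi)\gtrsim\int\bigl(\cN^2+\phi^2+|\nabla\phi|^2\bigr)\dd y.
\]
This implies \eqref{eq:coercive}, because $\cD_\bz X$ is negligible for $r\ge\rho/10$ and vanishes for $r\ge3\rho/4$. The proof of Proposition~\ref{prop:verification} is complete.
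\end{proof}

\section{Proof of the main results}\label{sec:main-proof}
Since $S_K$ has zero capacity, there are locally cutoffs vanishing near $S_K$ that tend to $1$ in $W^{1,2}$. Inserting them shows that a map of locally finite energy which is smooth and harmonic off $S_K$ is weakly harmonic. It also shows that stability need only be tested on smooth fields supported off $S_K$; it then holds for all bounded, compactly supported $W^{1,2}$ fields.

\subsection{The round target}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $v_M=v$ from \eqref{eq:v} and $g_M=g$ from \eqref{eq:metric}. By Theorem~\ref{thm:repair}, $v$ is $g$-harmonic off $S_K$, hence weakly harmonic. The right side of \eqref{eq:inner} vanishes for the matrix $\ba$ of $g$, so $v$ is stationary. Parts (ii) and (iii) follow from Proposition~\ref{prop:verification}(i) and the properties of $H$.

The index form for $g$ is
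\[
Q_g(\xi)=Q_0(\xi)+\int H^{ab}\bigl(\ip{\cD_a\xi}{\cD_b\xi}-\ip{v_a\wedge\xi}{v_b\wedge\xi}\bigr).
\]
Apply \eqref{eq:bochner} to $(1-\chi_{\rho/10})\xi$. Since $H$ is negligible and vanishes for $r<\rho/5$,
\[
|Q_g(\xi)-Q_0(\xi)|\le\int_{r\ge\rho/10}\ep\,\bigl(|\cD_\bz\xi|^2+|\xi|^2\bigr).
\]
For large $M$, \eqref{eq:coercive} gives $Q_g(\xi)\gtrsim\int|\xi|^2$. This proves (iv).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sharp}]
Put $\omega(s)=\min\{\Psi(s)/s^{n-2},\log(1/s)\}$, which tends to infinity as $s\to0$. Choose a strictly decreasing sequence $\epsilon_N\to0$, with $\epsilon_0=1/2$ and $\epsilon_{N+1}\ge\epsilon_N/2$. Let it decay so slowly that $\epsilon_N\,\omega(s)\ge c>0$ for $s\le2^{1-N}$ and all large $N$.

Let $E\subset[0,1/2]$ be the Cantor set whose $N$th generation consists of $2^N$ intervals of length $l_N=2^{-N}\epsilon_N$, as in \cite[Section~5]{JLY}. It is null. For large $N$, its natural probability measure gives an interval of length $s\in[l_N,l_{N-1})$ mass at most $6\cdot2^{-N}\le Cs\,\omega(s)$.

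Take the product of this measure with Lebesgue measure on a small cube in $\R^{n-3}$. By the mass distribution principle, $K=E\times\R^{n-3}$ has positive Hausdorff measure in the unit ball for both gauges $\Psi(s)$ and $s^{n-2}\log(1/s)$. The second implies that the dimension is $n-2$. Since $K$ satisfies \eqref{eq:hardy}, Theorem~\ref{thm:main} with $R_0=1$ gives the first assertion.

A non-flat compact symmetric space admits a totally geodesic homothetic immersion of the round $\sph$ \cite{Helgason}. Composition with it preserves harmonicity off $S_K$ and multiplies $\mathcal I(X)$ by a constant. The singular set is unchanged, by the statement on essential ranges in Proposition~\ref{prop:verification}(i).
\end{proof}

\subsection{The flat domain}
The target metric below is that of \cite[Theorem~2.1]{JLY}, written in dimension $n$. We include the short verification, and then prove stability.

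\begin{proof}[Proof of Theorem~\ref{thm:flat}]
View $\sph\subset\R^3$, and put $e=\tau(v)$ and $\mathcal F_l=-2e\cdot v_l$. These fields extend smoothly to $\R^n$ and tend to zero in $C^\infty$ as $M\to\infty$. Choose $\Xi$, tending to zero in $C^\infty$, with $\Delta\Xi=\mathcal F/2$ on $B^n_{2R_0}$. Put $\Lambda_{il}=\partial_i\Xi_l+\partial_l\Xi_i$.

Embed $B^n_{2R_0}$ in a large flat torus $\T^n$. On $\sph\times\T^n$ take the metric $g_{\sph}+G_{il}(p,x)\,\mathrm dx^i\mathrm dx^l$, where
\[
G(p,x)=I+\chi(|x|/R_0)\Bigl(\Lambda(x)+\frac2n(e(x)\cdot p)I\Bigr).
\]
Let $U(x)=(v(x),x)$ on $B^n_{R_0}$. Since $e\cdot v=0$, the Euler--Lagrange expressions of $U$ off $S_K$ are
\[
\tau(v)-\tfrac12\nabla_p\tr G=e-e=0,\qquad
\partial_i\Lambda_{il}-\tfrac12\partial_l\tr\Lambda-\partial_le\cdot v=\Delta\Xi_l+e\cdot v_l=0.
\]
So $U$ is weakly harmonic. By \eqref{eq:inner} with $\ba=I$, the stress tensor $|\nabla v|^2I-2(\ip{v_i}{v_l})$ has distributional divergence $\mathcal F$. The stress tensor of $U$ exceeds it by $(n-2+\tr\Lambda)I-2\Lambda$, whose divergence is $-2\Delta\Xi=-\mathcal F$. Hence $U$ is stationary, with the same singular set as $v$.

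Assume \eqref{eq:hardy}, and vary $U$ by $(\exp_v(s\xi),x+s\vartheta)$. The torus part of the energy contains no derivative of the spherical component. So the second variation is at least
\[
Q_0(\xi)+\int|\nabla\vartheta|^2
-C\norm{G-I}_{C^2}\int\bigl(|\xi|^2+|\vartheta|^2+|\nabla\vartheta|^2\bigr).
\]
By \eqref{eq:coercive} and Poincar\'e's inequality, this is nonnegative for large $M$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Bethuel} F. Bethuel, \emph{On the singular set of stationary harmonic maps}, Manuscripta Math. \textbf{78} (1993), 417--443.
\bibitem{DWW} Z. Dai, H. Wang, and W. Wang, \emph{$W^{2,1}$ estimate for stationary harmonic maps}, arXiv:2612.14977, 2026.
\bibitem{DHLS} C. De Lellis, J. Hirsch, Z. Lihn, and L. Spolaor, \emph{Stationary varifolds with singularities II}, arXiv:2609.20647, 2026.
\bibitem{Evans} L. C. Evans, \emph{Partial regularity for stationary harmonic maps into spheres}, Arch. Rational Mech. Anal. \textbf{116} (1991), 101--113.
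\bibitem{GH} M. Giaquinta and S. Hildebrandt, \emph{A priori estimates for harmonic mappings}, J. Reine Angew. Math. \textbf{336} (1982), 124--164.
\bibitem{HLP} R. Hardt, F.-H. Lin, and C.-C. Poon, \emph{Axially symmetric harmonic maps minimizing a relaxed energy}, Comm. Pure Appl. Math. \textbf{45} (1992), 417--459.
\bibitem{Helein} F. H\'elein, \emph{R\'egularit\'e des applications faiblement harmoniques entre une surface et une vari\'et\'e riemannienne}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{312} (1991), 591--596.
\bibitem{Helgason} S. Helgason, \emph{Totally geodesic spheres in compact symmetric spaces}, Math. Ann. \textbf{165} (1966), 309--317.
\bibitem{HKW} S. Hildebrandt, H. Kaul, and K.-O. Widman, \emph{An existence theorem for harmonic mappings of Riemannian manifolds}, Acta Math. \textbf{138} (1977), 1--16.
\bibitem{HongWang} M.-C. Hong and C.-Y. Wang, \emph{On the singular set of stable-stationary harmonic maps}, Calc. Var. Partial Differential Equations \textbf{9} (1999), 141--156.
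\bibitem{Hsu} D. Hsu, \emph{An approach to the regularity for stable-stationary harmonic maps}, Proc. Amer. Math. Soc. \textbf{133} (2005), 2805--2812.
\bibitem{JLY} W. Jiang, C. Li, and W. Yu, \emph{Prescribed singular sets for stationary harmonic maps}, arXiv:2609.21443, 2026.
\bibitem{LiWang} S. Li and Z. Wang, \emph{A stationary harmonic map with a nonstationary tangent map}, arXiv:2610.17938, 2026.
\bibitem{XLi} X. Li, \emph{Optimal regularity of stable harmonic maps to spheres}, arXiv:2608.20272, 2026.
\bibitem{Lin} F.-H. Lin, \emph{Gradient estimates and blow-up analysis for stationary harmonic maps}, Ann. of Math. (2) \textbf{149} (1999), 785--829.
\bibitem{LinWang} F.-H. Lin and C.-Y. Wang, \emph{Stable stationary harmonic maps to spheres}, Acta Math. Sin. (Engl. Ser.) \textbf{22} (2006), 319--330.
\bibitem{MRR} F. Merle, P. Rapha\"el, and I. Rodnianski, \emph{Blowup dynamics for smooth data equivariant solutions to the critical Schr\"odinger map problem}, Invent. Math. \textbf{193} (2013), 249--365.
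\bibitem{NV17} A. Naber and D. Valtorta, \emph{Rectifiable-Reifenberg and the regularity of stationary and minimizing harmonic maps}, Ann. of Math. (2) \textbf{185} (2017), 131--227.
\bibitem{NV24} A. Naber and D. Valtorta, \emph{Energy identity for stationary harmonic maps}, arXiv:2401.02242, 2024.
\bibitem{RR} P. Rapha\"el and I. Rodnianski, \emph{Stable blow up dynamics for the critical co-rotational wave maps and equivariant Yang--Mills problems}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{115} (2012), 1--122.
\bibitem{Riviere} T. Rivi\`ere, \emph{Everywhere discontinuous harmonic maps into spheres}, Acta Math. \textbf{175} (1995), 197--226.
\bibitem{SU} R. Schoen and K. Uhlenbeck, \emph{A regularity theory for harmonic maps}, J. Differential Geom. \textbf{17} (1982), 307--335.
\bibitem{Simon95} L. Simon, \emph{Rectifiability of the singular set of energy minimizing maps}, Calc. Var. Partial Differential Equations \textbf{3} (1995), 1--65.
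\bibitem{Simon23} L. Simon, \emph{Stable minimal hypersurfaces in $\R^{N+1+\ell}$ with singular set an arbitrary closed $K\subset\{0\}\times\R^\ell$}, Ann. of Math. (2) \textbf{197} (2023), 1205--1234.
\bibitem{Stein} E. M. Stein, \emph{Singular Integrals and Differentiability Properties of Functions}, Princeton University Press, 1970.
\end{thebibliography}
\end{document}
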